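\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\sPf}{\mathscr{P}_\mathrm{fin}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}

\title[Dense groups of diffeomorphisms]{Dense groups of interval diffeomorphisms are not amenable,\\ or random finite sets that flee to the ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group of $C^{1+\alpha}$ diffeomorphisms of the closed interval cannot be amenable if it is $C^0$-dense among increasing homeomorphisms. This answers a question of Akhmedov in every H\"older class above $C^1$, and extends the non-amenability of Thompson's group $F$ to a class of groups defined by dynamics alone. More precisely, random finite sets that are almost invariant under such a group must escape to the endpoints.
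\end{abstract}

\maketitle

\section{Introduction}
\subsection*{Results}
Let $G$ be a group of increasing homeomorphisms of $[0,1]$. We call $G$ \textbf{dense} if every increasing homeomorphism of $[0,1]$ is a uniform limit of elements of $G$. Equivalently, $G$ can bring any points $x_1<\cdots<x_n$ of $(0,1)$ arbitrarily close to any points $y_1<\cdots<y_n$. Even when $G$ consists of diffeomorphisms, no condition is imposed on the derivatives of these approximations.

\begin{itheorem}\label{thm:main}
Let $0<\alpha\leq 1$.

Every dense group of $C^{1+\alpha}$ diffeomorphisms of $[0,1]$ is non-amenable.
\end{itheorem}

Amenability is understood for the discrete topology, and the group need not be finitely generated. The obstruction is already visible on the finite subsets of the interval.

\begin{itheorem}\label{thm:sets}
Let $G$ be a dense group of $C^{1+\alpha}$ diffeomorphisms of $[0,1]$. Fix a compact interval $W\subseteq(0,1)$ and $\delta>0$.

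There are a finite set $S\subseteq G$ and $\epsilon>0$ with the following property. If the law of a random finite subset of $(0,1)$ is $\epsilon$-invariant in total variation under each $s\in S$, then that subset meets $W$ with probability at most $\delta$.
\end{itheorem}

In particular, the action on $(0,1)$ is not extensively amenable in the sense of~\cite{JMMS}.

\subsection*{Discussion of the results}
On the circle, a dense group contains a free group by ping-pong. On the interval this argument is not available. Thompson's group $F$ is dense and has no non-abelian free subgroup~\cite{BrinSquier}, and it is topologically conjugate to a group of $C^\infty$ diffeomorphisms~\cite{GhysSergiescu}. Nor can an obstruction be inherited from the closure, since the topological group $\Homeo_+([0,1])$ is extremely amenable~\cite{Pestov}.

The question whether density rules out amenability was raised by Akhmedov~\cite[\S1]{AkhDense}, who showed that it rules out solvability; see~\cite{AkhQuestions} for related problems on diffeomorphisms. He poses it for homeomorphisms. Our answer concerns the classes $C^{1+\alpha}$, and thus also $C^2$ and beyond; we claim nothing in class $C^0$ or $C^1$.

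Solvable groups of interval diffeomorphisms are rather well understood, see~\cite{Navas} and~\cite{BMRT}. Much less is known under the sole assumption of amenability~\cite[\S4.5]{Navas}, apart from Witte Morris's theorem that such groups are locally indicable~\cite{Morris}.

The closest earlier result is the non-amenability of $F$, recently proved by OpenAI~\cite{OpenAI}; see~\cite{KimLodha} for an exposition and~\cite{Juschenko} for a version with finite sets. It is the special case $G=F$ of Theorem~\ref{thm:main}. We do not offer an independent proof of that case: the recursive colouring of Section~\ref{sec:colour} is the one introduced in~\cite{OpenAI}. For $F$, it leads to a contradiction because two separated dyadic intervals can be moved affinely and independently of each other. A general dense group might well be free, and then it satisfies no relation of this kind. Our task is to produce a substitute.

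\medskip

We distinguish two cases, according to whether an element that is almost tangent to the identity at a hyperbolic fixed point has to be exactly tangent there. If so, we obtain exact relations on a Cantor set. They come from a pigeonhole argument near an endpoint, where words are distorted at an arbitrarily small exponential rate; Akhmedov~\cite{AkhZass} used such an argument to prove non-discreteness. If not, then renormalisation produces translations, as in the work of Nakai~\cite{Nakai} and Rebelo~\cite{Rebelo}. We then make do with approximate relations, and the H\"older condition lets the colouring withstand the errors.

\subsection*{Convention}
Throughout, $G$ is a dense group of $C^{1+\alpha}$ diffeomorphisms of $[0,1]$. Intervals are non-degenerate, and differentiable maps between them have positive derivative. For sets, $A<B$ means that $A$ lies entirely to the left of $B$. Words are positive words, read as compositions of maps. We write $\sPf$ for the collection of finite subsets of $(0,1)$.

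\section{Colouring by finite sets: A restless average}\label{sec:colour}
By a mean on $\sPf$ we understand a finitely additive probability measure defined on all its subsets. Call a mean \textbf{ubiquitous} if, for each open interval in $(0,1)$, almost every $E$ meets that interval. Our goal until Section~\ref{sec:end} is the following.

\begin{theorem}\label{thm:mean}
No ubiquitous mean on $\sPf$ is $G$-invariant.
\end{theorem}

We therefore suppose that $\mm$ is such a mean and seek a contradiction.

By a theorem of Benyamini--Sternfeld~\cite{BS}, there are $L,d>0$ and an $L$-Lipschitz self-map $\Phi$ of the closed unit ball of the real space $\ell^2$ such that $\|\Phi(x)-x\|\geq d$ for all $x$. We fix these data once and for all.

A \textbf{descent} consists of a metric space of \emph{nodes}, together with two objects for each node $u$:
\begin{itemize}
\item a compact interval $I(u)\subseteq (0,1)$, depending continuously on $u$;
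\item a compactly supported probability measure $Q_u$ on nodes, depending continuously on $u$ in the total variation norm.
\end{itemize}
The points of the support of $Q_u$ are the \emph{children} of $u$. We require that, for each $u$, the intervals of its $n$th generation descendants have lengths tending to zero uniformly as $n\to\infty$. For a function $p$ on nodes, we write $Qp(u)=\int p\dd Q_u$.

Given $E\in\sPf$, we colour the nodes with points of the unit ball by the rule
\begin{equation}\label{eq:rule}
p_E(u)=\begin{cases}\Phi\big(Qp_E(u)\big)&\text{if } |E\cap I(u)|\geq2,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
To construct $p_E$, start from the zero function and iterate the rule. The value at each node stabilises, since short enough intervals contain at most one point of $E$.

The mean $\mm$ defines a semi-inner product on bounded $\ell^2$-valued functions of $E$. Let $P(u)$ be the class of $E\mapsto p_E(u)$ in the resulting Hilbert space, and set
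\[
c(u,v)=\langle P(u),P(v)\rangle=\int\langle p_E(u),p_E(v)\rangle\dd\mm(E).
\]
On any compact set of nodes, the first case of~\eqref{eq:rule} applies throughout for almost every $E$, because $\mm$ is ubiquitous. For those $E$, the functions $p_E$ are equicontinuous on that set, and we get
\begin{equation}\label{eq:cont}
\|P(u)-P(v)\|\leq L\,\|Q_u-Q_v\|.
\end{equation}
The functions $Qp_E$ are equicontinuous too. Thus the integrals over compact sets of nodes occurring below are approximated by finite sums uniformly in $E$, and hence commute with $\mm$. For instance, $QP(u)$ is the class of $E\mapsto Qp_E(u)$.

We shall use the idea of~\cite{OpenAI} in the following form.

\begin{proposition}\label{prop:restless}
For every descent, $\sup_u\|Q^2P(u)-QP(u)\|\geq d^2/(2L^2)$.
\end{proposition}

\begin{proof}
Fix $u$ and write $z=Qp_E$. For almost every $E$ we have $z(u)=\int\Phi(z(v))\dd Q_u(v)$, whence
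\[
d\leq\|z(u)-\Phi(z(u))\|\leq L\int\|z(v)-z(u)\|\dd Q_u(v).
\]
Square this, apply Cauchy--Schwarz and average over $E$. With $Z=QP$, the outcome is
\begin{align*}
d^2/L^2&\leq\int\|Z(v)-Z(u)\|^2\dd Q_u(v)\\
&=\int\|Z\|^2\dd Q_u-\|Z(u)\|^2-2\big\langle QZ(u)-Z(u),Z(u)\big\rangle.
\end{align*}
Since $\|Z\|\leq1$, it remains to choose $u$ with $\|Z(u)\|$ arbitrarily close to its supremum.
\end{proof}

We shall contradict this by exhibiting descents for which $Q^2P-QP$ is uniformly as small as we please.

\section{Tangent versus almost tangent}\label{sec:tangent}
For a $C^{1+\alpha}$ map $\varphi$ on an interval $I$, let $H(\varphi,I)$ be the $\alpha$-H\"older constant of $\log\varphi'$ on $I$. The chain rule gives
\begin{equation}\label{eq:chain}
H(\psi\varphi,I)\leq H(\varphi,I)+H(\psi,\varphi I)\,(\sup\nolimits_I\varphi')^\alpha.
\end{equation}
Consider a family of self-maps of a compact interval $J$ with derivatives at most $1/2$ and with bounded $H(\cdot,J)$. By~\eqref{eq:chain}, all their compositions $\varphi$ still have bounded $H(\varphi,J)$, so that $\varphi'$ is comparable to $|\varphi J|$ on $J$. We refer to this as \textbf{bounded distortion}.

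Contractions are provided by the following well-known probabilistic form of Sacksteder's argument; compare~\cite{DKN}.

\begin{lemma}\label{lem:sack}
Let $a,b$ be $C^{1+\alpha}$ self-maps of a compact interval $J$ with disjoint images. The proportion of words $w$ of length $n$ in $a,b$ with $\sup_J w'\leq1/2$ tends to one as $n\to\infty$.
\end{lemma}

\begin{proof}
Choose $w=s_n\cdots s_1$ uniformly at random and let $J_i=s_i\cdots s_1J$. The $2^i$ possible intervals $J_i$ are disjoint, so $|J_i|$ has expectation at most $2^{-i}|J|$. The oscillation of $\log w'$ on $J$ is at most a constant times $\sum_{i<n}|J_i|^\alpha$, and hence has bounded expectation. On the other hand, the average $|J_n|/|J|$ of $w'$ tends to zero in probability.
\end{proof}

A point $x\in(0,1)$ is \textbf{hyperbolic} if some element of $G$ fixes it with derivative different from $1$. Such points exist by the lemma. They form a $G$-invariant set, which is therefore dense. We define
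\[
N(x)=\{g\in G: g(x)=x,\ g'(x)=1\},\qquad N(X)=\bigcap_{x\in X}N(x),
\]
and note that $gN(x)g^{-1}=N(gx)$.

Say that $\varphi$ \textbf{has scale $\rho$ at $x$} if it is defined on $I=[x-\rho,x+\rho]$ and $H(\varphi,I)\leq\rho^{-\alpha}$. Then $\varphi'$ stays within a factor $e$ of $\varphi'(x)$ on $I$, and $\varphi$ also has every smaller scale. A sequence $(k_n)$ is \textbf{infinitesimal at $x$} if the $k_n$ have scales $\rho_n$ at $x$ such that
\[
k_n'(x)\to1\quad\text{and}\quad k_n(x)-x=o(\rho_n).
\]
Here are two sources of such sequences.

\begin{lemma}\label{lem:compare}
Suppose that $\varphi_n$ and $\psi_n$ have scale $\rho_n$ at $x$, and that
\[
\psi_n'(x)/\varphi_n'(x)\to1,\qquad \psi_n(x)-\varphi_n(x)=o\big(\rho_n\varphi_n'(x)\big).
\]
Then $\varphi_n^{-1}\psi_n$ is infinitesimal at $x$, with scale a constant multiple of $\rho_n$.
\end{lemma}

\begin{proof}
After affine changes of variable in the source and target, $x=\varphi_n(x)=0$ and $\rho_n=\varphi_n'(0)=1$. Then $\varphi_n^{-1}$ is defined on $[-1/e,1/e]$, where its derivative and its constant $H$ are at most $e$. For large $n$, we have $\psi_n'\leq3$ on $[-1,1]$, and $\psi_n$ maps $[-\frac1{10},\frac1{10}]$ into $[-1/e,1/e]$. By~\eqref{eq:chain}, the map $k_n=\varphi_n^{-1}\psi_n$ has scale $10^{-1/\alpha}$ at $0$. Finally $k_n(0)\to0$ and $k_n'(0)=\psi_n'(0)/\varphi_n'(k_n(0))\to1$.
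\end{proof}

\begin{lemma}\label{lem:zoom}
Suppose that $\varphi_n\in G$ has scale $\rho_n$ at $x$ and that $v_n\in N(y_n)$. Let $I_n$ be an interval containing both $y_n$ and $\varphi_n[x-\rho_n,x+\rho_n]$. If
\[
H(v_n,I_n)\,|I_n|^{1+\alpha}=o\big(\rho_n\varphi_n'(x)\big),
\]
then $\varphi_n^{-1}v_n\varphi_n$ is infinitesimal at $x$, with scale a constant multiple of $\rho_n$.
\end{lemma}

\begin{proof}
We have $\rho_n\varphi_n'(x)=O(|I_n|)$, so that $\omega_n=H(v_n,I_n)|I_n|^\alpha$ tends to zero. On $I_n$ we have $|\log v_n'|\leq\omega_n$ and $|v_n-\mathrm{id}|=O(\omega_n|I_n|)$. By~\eqref{eq:chain}, the constant $H$ of $v_n\varphi_n$ on $[x-\rho_n,x+\rho_n]$ is at most $(1+O(\omega_n))\rho_n^{-\alpha}$. Thus Lemma~\ref{lem:compare} applies to $\psi_n=v_n\varphi_n$ with scale $\rho_n/2$.
\end{proof}

We call $G$ \textbf{rigid} if, for every hyperbolic point $x$, every sequence in $G$ that is infinitesimal at $x$ lies eventually in $N(x)$. Otherwise $G$ is \textbf{flexible}.

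\section{The rigid case: Pigeons at the endpoint}\label{sec:rigid}
In this section $G$ is rigid. We work towards elements that act in a prescribed way at one hyperbolic point whilst being tangent to the identity at another.

The following remark will be used in both cases. If a homeomorphism $\psi$ is supported in an interval $V$ and if $\eta V\cap V=\varnothing$, then
\begin{equation}\label{eq:comm}
[\psi,\eta]:=\psi\eta\psi^{-1}\eta^{-1}\quad\text{coincides with $\psi$ on $V$.}
\end{equation}
Hence commutators are dense in $\Homeo_+([0,1])$, and so is the group $[G,G]$. Its elements have derivative $1$ at the endpoints.

\begin{lemma}\label{lem:ab}
There are $a,b\in[G,G]$ and compact intervals $U_0,W_0\subseteq(0,1)$, with $U_0$ in the interior of $W_0$, such that:
\begin{enumerate}
\item there are $z<1$ arbitrarily close to $1$ for which both $a$ and $b$ map $[z,1]$ into itself;
\item if $w,\bar w$ are distinct words in $a,b$ of the same length, then $w^{-1}\bar w$ or its inverse maps $W_0$ into $U_0$.
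\end{enumerate}
\end{lemma}

\begin{proof}
For each of the four pairs of signs $(\sigma,\tau)$, choose compact intervals $A<B$ in $(0,1)$, all eight being disjoint. Require that $a^\sigma$ and $b^\tau$ map each of the corresponding $A,B$ into its own interior, with
\[
a^\sigma A<b^\tau A\quad\text{and}\quad a^\sigma B>b^\tau B.
\]
These conditions define a non-empty open set of pairs of homeomorphisms, so they can be met in $[G,G]$. For at least one pair of signs, $a^\sigma$ and $b^\tau$ satisfy~(1). We rename them $a,b$ and retain their intervals $A,B$.

Suppose that at the leftmost place where they differ, $w$ has the letter $a$ and $\bar w$ the letter $b$. Then $wA<\bar wA$ and $wB>\bar wB$. Thus $q=w^{-1}\bar w$ satisfies $qA>A$ and $qB<B$. Take for $W_0$ the convex hull of $A\cup B$ and for $U_0$ the closed gap between $A$ and $B$.
\end{proof}

\begin{lemma}\label{lem:pigeon}
Let $f\in[G,G]$ be such that $f^{-1}$ maps $[z,1]$ into itself for some $z<1$ arbitrarily close to $1$. Let $U,W\subseteq(0,1)$ be compact intervals and let $\theta>0$.

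There is $z<1$ with the following property. If $X\subseteq(z,1)$ consists of at most two hyperbolic points, then for all large $m$ there is $q_m\in G$ such that
\[
q_mW\subseteq U,\qquad f^mq_mf^{-m}\in N(X),
\]
and such that $\sup q_m'$, $\sup 1/q_m'$ and $H(q_m,[0,1])$ are at most $e^{\theta m}$.
\end{lemma}

\begin{proof}
Enlarging $W$, we can assume that $U$ lies in its interior. By density there is $h\in G$ with $hW\subseteq W_0$ and $hU\supseteq U_0$. We shall take
\[
q_m=h^{-1}w^{-1}\bar wh,
\]
where $w,\bar w$ are words in $a,b$ of length $n=\lfloor\beta m\rfloor$. By~\eqref{eq:chain}, the three quantities to be bounded grow at most exponentially in $n$. We can thus fix $0<\beta<1$ so that the bounds hold for all such words when $m$ is large.

Choose $\epsilon>0$ with $16\epsilon/\alpha<\beta\log2$. Let $z_0<1$ be such that $a,b$ map $[z_0,1]$ into itself with derivatives in $[e^{-\epsilon},e^\epsilon]$ there. Let $z<1$ have the same property for $f^{-1}$, and satisfy moreover $h(z)\geq z_0$.

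Consider the $2^n$ maps $\varphi_w=whf^{-m}$. On $[z,1]$, the logarithm of the derivative of each partial product of $\varphi_w$ is at most $2\epsilon m+O(1)$ in absolute value. Using~\eqref{eq:chain}, we get for large $m$
\[
|\log\varphi_w'|\leq3\epsilon m\ \text{ on }[z,1],\qquad H(\varphi_w,[z,1])\leq e^{3\epsilon m}.
\]
Hence $\varphi_w$ has scale $\rho=e^{-3\epsilon m/\alpha}$ at each $x\in X$.

For each $x\in X$, record $\varphi_w(x)$ with precision $\rho e^{-4\epsilon m}$ and $\log\varphi_w'(x)$ with precision $1/m$. For large $m$ there are at most $e^{16\epsilon m/\alpha}<2^n$ possible records, so two distinct words $w,\bar w$ share the same one. We name them so that $w^{-1}\bar wW_0\subseteq U_0$, which gives $q_mW\subseteq U$. By Lemma~\ref{lem:compare}, the sequence $\varphi_w^{-1}\varphi_{\bar w}=f^mq_mf^{-m}$ is infinitesimal at each $x\in X$. Rigidity completes the proof.
\end{proof}

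\begin{corollary}\label{cor:rich}
Let $X$ consist of at most two hyperbolic points. Let $U,W\subseteq(0,1)$ be compact intervals, both to the left of $X$ or both to its right. Then some element of $N(X)$ maps $W$ into $U$.
\end{corollary}

\begin{proof}
Our assumptions on $G$ are preserved by the flip $x\mapsto1-x$, so we can assume $U,W<X$. Choose compact intervals $U_1$ in the interior of $U$, and $W_1\subseteq(0,1)$ containing $W$ in its interior. Lemma~\ref{lem:pigeon} for $f=\mathrm{id}$ and $U_1,W_1$ provides some $z$. By density there is $g\in G$ with $gW\subseteq W_1$, $gU\supseteq U_1$ and $gX\subseteq(z,1)$. There is then $q\in N(gX)$ with $qW_1\subseteq U_1$, and $g^{-1}qg$ is as required.
\end{proof}

Choose disjoint compact intervals $J^+,J^-\subseteq(0,1)$. By density, there are two elements of $[G,G]$ which map $J^+$ to disjoint subsets of its interior, and whose inverses do the same for $J^-$. By Lemma~\ref{lem:sack}, some word $f$ in these elements satisfies
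\[
f'\leq1/2\ \text{ on }J^+,\qquad (f^{-1})'\leq1/2\ \text{ on }J^-.
\]
It has hyperbolic fixed points $y^\pm$ in the interior of $J^\pm$. After possibly exchanging $f$ with $f^{-1}$ and $+$ with $-$, it satisfies the hypothesis of Lemma~\ref{lem:pigeon}.

\begin{proposition}\label{prop:jets}
There is $z<1$ such that the following holds. Let $x<\bar x$ be hyperbolic points in $(z,1)$ and let $v\in N(y^+)$ satisfy $v(x)<\bar x$. Then there is $g\in N(\bar x)$ with $v^{-1}g\in N(x)$.
\end{proposition}

\begin{proof}
Let $z$ be given by Lemma~\ref{lem:pigeon} for $W=J^-$, $U=J^+$ and $\theta=\alpha^2/10$. We can increase it so that $J^\pm\subseteq(0,z)$. The set $X=\{\bar x,v^{-1}\bar x\}$ lies to the right of $x$; let $q_m$ be the corresponding elements. By Corollary~\ref{cor:rich}, some $h\in N(X)$ maps $x$ into the interior of $J^-$. Thus
\[
k_m=f^mq_mf^{-m}h\ \in\ N(X).
\]
We claim that $k_m^{-1}vk_m\in N(x)$ for large $m$. We shall apply Lemma~\ref{lem:zoom} twice, using bounded distortion for $f^{\pm m}$ on $J^\pm$.

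First consider $\varphi_m=f^mq_m$ at the point $y^-$. By~\eqref{eq:chain}, it has scale $\rho_m=e^{-2\theta m/\alpha}$ for large $m$. The interval $I_m=f^mJ^+$ contains $y^+$ and $\varphi_mJ^-$. Up to a constant factor, $\rho_m\varphi_m'(y^-)$ is at least $e^{-3\theta m/\alpha}|I_m|$, whereas $|I_m|^\alpha\leq2^{-\alpha m}$. Since $3\theta/\alpha<\alpha\log2$, Lemma~\ref{lem:zoom} applies. By rigidity, the element $u_m=\varphi_m^{-1}v\varphi_m$ lies eventually in $N(y^-)$. Moreover, it has scale a constant multiple of $\rho_m$ at $y^-$.

Next consider $f^{-m}$ at the hyperbolic point $h(x)$, where it has a scale independent of $m$. This time let $I_m=f^{-m}J^-$. It contains $y^-$ and has length at most $2^{-m}=o(\rho_m)$, so that
\[
H(u_m,I_m)\,|I_m|^\alpha=O\big(e^{2\theta m}2^{-\alpha m}\big)\longrightarrow0.
\]
As $(f^{-m})'(hx)$ is comparable to $|I_m|$, Lemma~\ref{lem:zoom} and rigidity give $f^mu_mf^{-m}\in N(hx)$ for large $m$. This is the claim.

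Fix such a $k=k_m$ and let $g=vk^{-1}v^{-1}k$. Then $v^{-1}g\in N(x)$ by the claim. Both $k$ and $vk^{-1}v^{-1}$ lie in $N(\bar x)$ because $k\in N(X)$.
\end{proof}

We now upgrade tangency at a point to equality on a self-similar set. Fix $D\geq2$, a compact interval $J\subseteq(z,1)$ to the right of $y^+$, and compact intervals $U_1<\cdots<U_D$ in the interior of $J$. Corollary~\ref{cor:rich} gives $g_i\in N(y^+)$ with $g_iJ\subseteq U_i$. By Lemma~\ref{lem:sack}, some word $r$ in $g_1,g_2$ has $r'\leq1/2$ on $J$. Let $y\in J$ be its fixed point and set $y_i=g_i(y)$. All these points are hyperbolic.

For $m$ at least some $m_0$, the maps
\[
w_i=g_ir^m\qquad(1\leq i\leq D)
\]
have derivative at most $1/2$ on $J$, and $H(w_i,J)$ is bounded independently of $m$. Let $K_m$ be the set of all points $w(y)$, where $w$ is a possibly empty word in the $w_i$. It contains $y_i=w_i(y)$, and $w_iK_m\subseteq K_m$.

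\begin{lemma}\label{lem:fix}
For each $v\in N(y)$ there is $\ell_0$ such that $v$ fixes $r^\ell K_m$ pointwise for all $\ell\geq\ell_0$ and all $m\geq m_0$.
\end{lemma}

\begin{proof}
We show that $v\in N(r^\ell K_m)$. Suppose that this fails for some $\ell_n\to\infty$ and $m_n\geq m_0$. Take each time a shortest word witnessing the failure. It is not empty since $r^\ell y=y$; we write it as $ww_t$, and can assume that $t$ does not depend on $n$. With $\varphi_n=r^{\ell_n}w$ we have
\[
v\in N(\varphi_ny)\quad\text{but}\quad v\notin N(\varphi_ny_t).
\]
By bounded distortion, the $\varphi_n$ have a common scale at $y_t$, and $\varphi_n'(y_t)$ is comparable to the length of $I_n=\varphi_nJ$, which tends to zero. Lemma~\ref{lem:zoom} and rigidity give $\varphi_n^{-1}v\varphi_n\in N(y_t)$ for large $n$, a contradiction.
\end{proof}

Write $g\equiv h$ if $g$ and $h$ agree on $K_m$. This relation is preserved by left multiplication by $G$ and by right multiplication by the $w_i$.

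\begin{proposition}\label{prop:relations}
Let $m$ be large enough. For all $i<j$ and $t$ in $\{1,\ldots,D\}$ there is $g\in G$ such that
\[
gw_i\equiv w_iw_t\quad\text{and}\quad gw_j\equiv w_j.
\]
\end{proposition}

\begin{proof}
It suffices to treat each triple $i,j,t$ separately. Apply Proposition~\ref{prop:jets} to the points $y_i<y_j$ and to $v=g_irg_i^{-1}$. We obtain $\gamma\in N(y_j)$ with $g_i^{-1}v^{-1}\gamma g_i\in N(y)$. By Lemma~\ref{lem:fix}, there is $\ell_0$ independent of $m$ such that
\[
\gamma g_ir^\ell\equiv g_ir^{\ell+1}\qquad\text{for all }\ell\geq\ell_0.
\]
Apply the proposition again, now with $v=g_ir^{\ell_0}g_tg_i^{-1}$, which maps $y_i$ into $U_i$. In the same way we obtain $h\in N(y_j)$, independent of $m$, such that $hw_i\equiv g_ir^{\ell_0}w_t$ for large $m$. Therefore $g=\gamma^{m-\ell_0}h$ satisfies
\[
gw_i\equiv\gamma^{m-\ell_0}g_ir^{\ell_0}w_t\equiv g_ir^mw_t=w_iw_t.
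\]
Finally, Lemma~\ref{lem:fix} applied to $g_j^{-1}\gamma g_j$ and $g_j^{-1}hg_j$ gives $\gamma w_j\equiv w_j\equiv hw_j$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean} for rigid groups]
Fix $m$ as in the proposition. Consider the descent whose nodes are the elements of the discrete set $G$, with $I(g)=[g(y_1),g(y_2)]$ and with $Q_g$ uniform on $gw_1,\ldots,gw_D$. The construction of the colouring shows that $p_{hE}(hg)=p_E(g)$ for $h\in G$, and that $p_E(g)$ depends only on the $\equiv$-class of $g$. Hence $c$ is invariant under the diagonal action of $G$ and depends only on $\equiv$-classes.

Proposition~\ref{prop:relations} now yields
\[
c(w_iw_t,w_jw)=c(w_i,w_jw)
\]
for all $i<j$, all $t$ and all words $w$. It follows that the vectors $\Delta_i=QP(w_i)-P(w_i)$ are pairwise orthogonal. They have norm at most $2$, and their average is the value of $Q^2P-QP$ at the identity. By invariance,
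\[
\|Q^2P(g)-QP(g)\|\leq2/\sqrt D\qquad\text{for all }g\in G.
\]
For large $D$ this contradicts Proposition~\ref{prop:restless}.
\end{proof}

\section{The flexible case: Sliding and zooming}\label{sec:flex}
Suppose that $f\in G$ fixes $y\in(0,1)$ with $f'(y)=\lambda<1$, and let $B$ be the basin of attraction of $y$. The series $\sum_{n\geq0}\log(f'\circ f^n/\lambda)$ converges in $C^\alpha$ on compact subsets of $B$. Hence $\lim_n\lambda^{-n}(f^n-y)$ is a diffeomorphism $B\to\RR$, locally of class $C^{1+\alpha}$, which conjugates $f$ to $x\mapsto\lambda x$. This is the classical \textbf{linearising chart}.

In this chart, each element of $G$ becomes a partially defined map of $\RR$. By density, every increasing homeomorphism of $\RR$ is approximated uniformly, on any compact interval, by elements of $G$ defined on that interval. In view of~\eqref{eq:chain}, the change of coordinate does not affect whether a sequence is infinitesimal.

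From now on $G$ is flexible.

\begin{lemma}\label{lem:trans}
One can choose $f$ and $y$ so that the following holds in the linearising chart. There are arbitrarily small $\tau\neq0$ for which $x\mapsto x+\tau$ is a locally uniform limit of elements $k_n\in G$ satisfying $H(k_n,I)\to0$ for every compact interval $I$.
\end{lemma}

\begin{proof}
There is a hyperbolic point $y$ and a sequence $(k_n)$, infinitesimal at $y$, with no term in $N(y)$. We work in a linearising chart at $y$.

We first arrange that $k_n(0)\neq0$. If no subsequence has this property, then eventually $k_n(0)=0$ and $k_n'(0)\neq1$. As $j\to\infty$, the conjugates $f^{-j}k_nf^j$ converge locally in $C^1$ to the dilation by $k_n'(0)$, with constants $H$ tending to zero. Given a hyperbolic point $\bar y\neq0$ in the chart, a diagonal sequence is thus infinitesimal at $\bar y$ and moves $\bar y$. We then replace $y$ by $\bar y$.

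Now let $\epsilon>0$ and choose $j_n$ with $\lambda\epsilon<\lambda^{-j_n}|k_n(0)|\leq\epsilon$. The conjugate $f^{-j_n}k_nf^{j_n}$ has scale $\lambda^{-j_n}\rho_n$ at $0$, which tends to infinity since $k_n(0)=o(\rho_n)$. Its derivative at $0$ tends to $1$. A subsequence therefore converges as required, with $\lambda\epsilon\leq|\tau|\leq\epsilon$.
\end{proof}

We stay in this chart for the rest of the section. Let $\Gamma$ consist of all compositions of elements of $G$ and translations of $\RR$, each with its natural domain. Let $\Gamma_0$ consist of those that fix $0$ with derivative $1$.

\begin{lemma}\label{lem:sweep}
Let $V\subseteq(-\infty,0)$ be a compact interval.
\begin{enumerate}
\item Some $\gamma\in\Gamma_0$ fixes a point $x_1\in V$ with $\gamma'(x_1)<1$.
\item There are a point $x_0$ and a family $(h_\tau)_{0\leq\tau\leq T}$ in $\Gamma_0$, all defined at $x_0$, such that the points $h_\tau(x_0)$ cover $V$. The family is given by a single product of fixed elements of $G$ and of translations depending continuously on $\tau$.
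\end{enumerate}
\end{lemma}

\begin{proof}
For a map $g$ defined at $\tau$, set $g_\tau(x)=g(x+\tau)-g(\tau)$. This map fixes $0$, so that $[g_\tau,k_0]\in\Gamma_0$ for $g,k\in G$ defined at $\tau$ and $0$ respectively.

Let $\psi$ be a homeomorphism supported in a compact interval $V'\subseteq(-\infty,0)$ containing $V$. Choose $\eta$ compactly supported in $(-\infty,0)$ with $\eta V'\cap V'=\varnothing$. If $g,k\in G$ approximate $\psi,\eta$ on a large interval, then $[g_0,k_0]$ approximates $\psi$ on $V'$ by~\eqref{eq:comm}. In particular, two elements of $\Gamma_0$ map $V$ to disjoint subintervals of $V$, and Lemma~\ref{lem:sack} gives~(1).

For~(2), choose $x_0$ and $\psi$ with $x_0<V<\psi(x_0)$, and $\eta$ as before. Let $\xi(x)=\psi(x-T)+T$, with $T$ so large that $\xi$ is supported in $(0,T)$. Then $\xi_0=\xi$ commutes with $\eta$, whilst $\xi_T=\psi$. Thus the path $\tau\mapsto[\xi_\tau,\eta](x_0)$ leads from $x_0$ to $\psi(x_0)$. All these homeomorphisms have uniformly bounded displacement. Therefore, if $g,k\in G$ approximate $\xi,\eta$ well enough on a large enough interval, then $h_\tau=[g_\tau,k_0]$ is defined at $0$ and $x_0$ for all $\tau\in[0,T]$, and $h_0(x_0)<V<h_T(x_0)$. We conclude by continuity.
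\end{proof}

We define a descent depending on a parameter $R\geq1$, taken so large that $Le^{-\alpha R}\leq1/2$. The nodes are all compact intervals of $\RR\cong B$, and we write $(x,s)$ for the node $[x,x+e^{-s}]$. The measure $Q_{(x,s)}$ is the law of
\begin{equation}\label{eq:Q}
\big(x+\tfrac12e^{-s}\zeta,\ s+R+R\zeta'\big),
\end{equation}
where $\zeta,\zeta'$ are independent and uniform in $[0,1]$. This rule commutes with increasing affine maps. Children are contained in their parent and are shorter by a factor at least $e^R$.

\emph{All constants in the remainder of this section are independent of $R$.}

\begin{lemma}\label{lem:stable}
There is a constant $C$ such that, for all $g\in G$ and all nodes $I,J$ in the domain of $g$,
\[
|c(gI,gJ)-c(I,J)|\leq C\big(H(g,I)|I|^\alpha+H(g,J)|J|^\alpha\big).
\]
\end{lemma}

\begin{proof}
Let $\omega(I)=H(g,I)|I|^\alpha$. We first check that
\begin{equation}\label{eq:tv}
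\|g_*Q_I-Q_{gI}\|\leq C_0\,\omega(I)
\end{equation}
for an absolute constant $C_0$. We can assume that $\omega=\omega(I)\leq1$ and, after affine changes of variable, that $I=gI=[0,1]$. Then $|\log g'|\leq\omega$. The measure $Q_I$ is the restriction of $\frac2R\dd x\dd s$ to the rectangle $[0,\frac12]\times[R,2R]$. In terms of the endpoints $x<x'$ of a node, $\dd x\dd s=\dd x\dd x'/(x'-x)$. Hence $g$ distorts this measure by a factor $e^{O(\omega)}$, and it moves $x$ and $s$ by $O(\omega)$. The positive part of $g_*Q_I-Q_I$ therefore has mass $O(\omega)$, which proves~\eqref{eq:tv}.

Set $C=2LC_0$. We claim that $\|p_{gE}(gI)-p_E(I)\|\leq C\omega(I)$ for all $E$ and $I$. This holds for the zero function, so it suffices to see that it survives an application of the rule~\eqref{eq:rule}. The same case of the rule applies on both sides. Every child $I'$ of $I$ has $\omega(I')\leq e^{-\alpha R}\omega(I)$. By~\eqref{eq:tv}, the new difference is thus at most
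\[
L\big(C_0+Ce^{-\alpha R}\big)\,\omega(I)\leq C\omega(I).
\]
The lemma follows from the claim and the invariance of $\mm$.
\end{proof}

By~\eqref{eq:cont} and~\eqref{eq:Q}, the function $c(x,s;y,t)$ is continuous, and it is Lipschitz in $s$ and $t$ with a constant independent of $R$. Lemma~\ref{lem:stable} shows that $c$ is invariant under the dilation $f$, and also under the translations obtained in Lemma~\ref{lem:trans}. These generate a dense subgroup of $\RR$, so that $c$ is invariant under all translations.

Consequently, for any $h\in\Gamma_0$ defined at $x$, for $R$ large and all $s,t\geq R$,
\begin{equation}\label{eq:move}
c(x,s;0,t)=c\big(h(x),s-\log h'(x);0,t\big)+O(e^{-\alpha R}).
\end{equation}
Indeed, apply Lemma~\ref{lem:stable} or translation invariance to each factor of $h$ in turn, and note that $h$ maps the node $(x,s)$ to $(h(x),s-\log h'(x)+O(e^{-\alpha s}))$. The estimate is uniform as $x$ and the translations occurring in $h$ range over a compact set on which the composition is defined.

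Define the averages
\[
A(x,\sigma,t)=\frac1R\int_\sigma^{\sigma+R}c(x,s;0,t)\dd s.
\]

\begin{lemma}\label{lem:flat}
Let $V\subseteq(-\infty,0)$ be a compact interval. As $R\to\infty$, we have
\[
A(x,\sigma,t)-A(\bar x,\bar\sigma,t)\longrightarrow0
\]
uniformly in $x,\bar x\in V$, in $\sigma,\bar\sigma\in[R,4R]$ and in $t\geq R$.
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem:sweep}. Any $x\in V$ is sent to $x_1$ by a map of the form $h_{\tau'}h_\tau^{-1}$, whose log-derivative at $x$ is bounded. Since $|c|\leq1$, a bounded change of $\sigma$ alters $A$ by $O(1/R)$. Thus~\eqref{eq:move} gives
\[
A(x,\sigma,t)=A(x_1,\sigma,t)+O(1/R).
\]
Next, \eqref{eq:move} applied to $\gamma$ shows that $A(x_1,\sigma,t)$ changes by $O(e^{-\alpha R})$ when $\sigma$ increases by the fixed amount $-\log\gamma'(x_1)>0$. In $O(R)$ such steps, the smaller of $\sigma,\bar\sigma$ comes within bounded distance of the larger.
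\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean} for flexible groups]
We show that $\|Q^2P(u)-QP(u)\|$ tends to zero uniformly in $u$ as $R\to\infty$, contrary to Proposition~\ref{prop:restless}. Using translations and $f$, we can assume that $u=(0,s_0)$ with $0\leq s_0\leq-\log\lambda$.

Condition on the variable $\zeta$ in~\eqref{eq:Q} for the first step of the descent from $u$. Let $\nu_\zeta$ be the conditional law of the grandchild minus the conditional law of the child. Then
\[
\|Q^2P(u)-QP(u)\|^2=2\iint_{0\leq\zeta<\bar\zeta\leq1}\Big(\iint c\dd\nu_\zeta\dd\nu_{\bar\zeta}\Big)\dd\zeta\dd\bar\zeta.
\]
Fix $0<\delta<1$. The inner expression is at most $4$, so the pairs with $\bar\zeta-\zeta<\delta$ contribute at most $8\delta$.

Suppose that $\bar\zeta-\zeta\geq\delta$, and fix a node $(y,t)$ in the support of $\nu_{\bar\zeta}$; then $t\geq R$. Both laws making up $\nu_\zeta$ are mixtures of measures for which the left endpoint $x$ is fixed and $s$ is uniform on some $[\sigma,\sigma+R]$. Here $x$ is within $e^{-R}$ of $\frac12e^{-s_0}\zeta$, and likewise $y$ is within $e^{-R}$ of $\frac12e^{-s_0}\bar\zeta$. For large $R$ we thus have
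\[
\sigma\in[R,4R]\quad\text{and}\quad x-y\in V:=[-1,-\lambda\delta/4].
\]
By translation invariance, $\int c(\,\cdot\,;y,t)\dd\nu_\zeta$ is a difference of two averages of numbers $A(x-y,\sigma,t)$. It tends to zero uniformly by Lemma~\ref{lem:flat}. Since $\delta$ was arbitrary, the proof is complete.
\end{proof}

\section{From means to random sets and amenability}\label{sec:end}
Theorem~\ref{thm:mean} is now established in both cases. Density improves it as follows.

\begin{corollary}\label{cor:escape}
Let $W\subseteq(0,1)$ be a compact interval. For every $G$-invariant mean on $\sPf$, almost every set is disjoint from $W$.
\end{corollary}

\begin{proof}
Let $\mm$ be an invariant mean. For an open interval $U$ with closure in $(0,1)$, let $M_U\subseteq\sPf$ consist of the sets meeting $U$. Any such interval can be mapped into any other by $G$, so $\mm(M_U)$ does not depend on $U$. Since $M_U$ increases with $U$, any two of these collections differ by a null set. If their common mass were positive, then conditioning $\mm$ on one of them would give a mean that is both invariant and ubiquitous.
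\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Otherwise, choose a counterexample for each pair $(S,\epsilon)$. Its law extends to a mean on $\sPf$; more conveniently, we need only test it on Borel subsets of $\sPf$, since all the functions of $E$ used above are Borel and the preceding arguments apply verbatim to means defined on the Borel sets. As $S$ increases and $\epsilon$ decreases, any weak-* cluster point of these laws is a $G$-invariant mean. It gives mass at least $\delta$ to the sets meeting $W$, which contradicts Corollary~\ref{cor:escape}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ubiquitous means form a $G$-invariant, convex, weak-* compact set. This set is non-empty by compactness, because any finitely many open intervals are met by a single finite set. If $G$ were amenable, it would fix one of these means, contradicting Theorem~\ref{thm:mean}.
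\end{proof}

\end{document}
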